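\documentclass[DIV=12,10pt]{scrartcl}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Mat}{Mat}

\title{Multiplying $n\times n$ matrices takes more than $3.6\,n^2$ nonscalar operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, over every field and for all large $n$, computing the product of two $n\times n$ matrices takes more than $3.6\,n^2$ nonscalar multiplications, even if the algorithm uses the commutativity of the entries. The best published bound in this model over arbitrary fields is $2.5\,n^2-3n$. For the tensor rank we obtain $3.63\,n^2$, where the best published bound is $3n^2-o(n^2)$.
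\end{abstract}

\section*{Introduction}

Let $k$ be a field, and let $A$ and $B$ be $n\times n$ matrices of commuting indeterminates. We ask how many multiplications are needed to compute $AB$ when $k$-linear operations are free.

\begin{definition}
A \emph{quadratic algorithm} of size $n$ and length $r$ is an identity
\[
	AB=\sum_{i=1}^r u_i(A,B)\,v_i(A,B)\,C_i,
\]
where $u_i,v_i$ are linear forms and $C_i\in\Mat_n(k)$. It is \emph{bilinear} if each $u_i$ depends only on $A$ and each $v_i$ only on $B$. The least length of a quadratic algorithm is the \emph{multiplicative complexity} $\bL_k(n)$, and the least length of a bilinear one is the \emph{rank} $\bR_k(n)$.
\end{definition}

Every division-free arithmetic circuit for $AB$ has at least $\bL_k(n)$ nonscalar multiplications. Over an infinite field, allowing divisions does not reduce the number of nonscalar operations, by a theorem of V.~Strassen \cite{Strassen}. One has $\bL_k(n)\leqslant\bR_k(n)\leqslant 2\bL_k(n)$; see \cite[Chapter~14]{BCS}.

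The published lower bounds for both quantities stop at $3n^2$, the total number of entries of $A$, $B$ and $AB$. Passing this value is a long-standing problem, even for the rank over a single field. We pass it for the smaller of the two quantities, and over all fields.

\begin{theorem}
	\label{thm:main}
	There is an $n_0$ such that $\bL_k(n)>3.6\,n^2$ for every field $k$ and every $n\geqslant n_0$.
\end{theorem}

For the rank, one more step raises the constant to $3.63$ (\cref{thm:rank} in \cref{sec:bilinear}).

The closest earlier results are the following.
\begin{itemize}
\item The theorem of A.~Alder and V.~Strassen \cite{AlderStrassen} gives $\bL_k(n)\geqslant 2n^2-1$.
\item M.~Bl\"aser proved the bound $\frac52n^2-3n$ over every field, first for the rank \cite{Blaser99} and then for the multiplicative complexity \cite{Blaser01}.
\item Over $\mathbb{F}_2$, N.~Bshouty \cite{Bshouty} obtained $\frac52n^2-o(n^2)$. A.~Shpilka \cite{Shpilka} raised this to $3n^2-o(n^2)$.
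\item J.~M.~Landsberg \cite{Landsberg} proved $\bR_{\mathbb{C}}(n)\geqslant 3n^2-o(n^2)$ by combining substitution with the Koszul flattenings of \cite{LandsbergOttaviani}. The error term was improved in \cite{MassarentiRaviolo}.
\item For explicit $N\times N\times N$ tensors designed for the purpose, rank $3N-O(\log N)$ is achieved in \cite{AFT}, and border rank $3N-o(N)$ in the recent paper \cite{Lovitz}. Matrix multiplication has $N=n^2$.
\end{itemize}

Koszul maps entered this subject through \cite{LandsbergOttaviani}, where they are taken on a space of matrices that makes the flattening invertible. We take them on a space of matrices of low rank, and study their kernels, which are linear syzygies in the sense of M.~Green \cite{Green}. The other borrowed devices are the substitution method \cite{Pan}, leading monomials in exterior algebras \cite{AHH}, an observation of H.~Flanders on spaces of linear maps \cite{Flanders}, and a differentiation argument of the kind used for bounded strength in \cite{Draisma,BDE}. Everything we need from them is proved below.

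\section{Proof of \cref{thm:main}}

Let $\cA,\cB,\cC$ be three copies of $\Mat_n(k)$, and let $\cW=\cA\oplus\cB$. Given a quadratic algorithm, put
\begin{align*}
	& c_i(C)=\tr(C_iC) && \text{a linear form on $\cC$,}\\
	& \varphi_i=(u_i,v_i) && \text{a linear map $\cW\to k^2$,}\\
	& \langle(u,v),(u',v')\rangle=uv'+u'v && \text{a perfect pairing on $k^2$.}
\end{align*}
Polarization gives, for $w=(A,B)$ and $w'=(A',B')$,
\begin{equation}
	\label{eq:polar}
	\tr\big((AB'+A'B)C\big)=\sum_{i=1}^r\langle\varphi_iw,\varphi_iw'\rangle\,c_i(C).
\end{equation}
In particular, the $\varphi_i$ have no common kernel, and neither do the $c_i$.

Here is the plan. We choose a space $U\subseteq\cC$ of low-rank matrices and measure how fast $\cW$ and $\cC$ grow under coordinatewise multiplication by the vectors $(c_i(f))_i$, $f\in U$. Low rank makes the multiples of $\cW$ almost orthogonal to $\cW$, so if $r$ is small then $\cW$ must grow slowly. On the other hand, we show that the slowly growing parts of two matrix spaces must have product zero, so they lie in complementary blocks. These two facts give integral inequalities that have no solution when $r\leqslant 3.6\,n^2$.

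\begin{lemma}
	\label{lemma:preparation}
	Let $\lambda_0<4$. Suppose that for infinitely many $\nu$ there is an algorithm of size $\nu$ and length at most $\lambda_0\nu^2$, over a field that may depend on $\nu$. Then there is a sequence of algorithms over infinite fields, of sizes $n\to\infty$ and lengths $r\leqslant(\lambda_0+o(1))n^2$, with subspaces $U_*\subseteq\cC$ such that
	\begin{enumerate}[label=(\alph*)]
		\item $\dim U_*\to\infty$;
		\item the number of $i$ with $c_i(f)=0$ is $o(n^2)$, uniformly in $0\neq f\in U_*$;
		\item $\cA^0=\{A\in\cA\mid fA=0\text{ for all }f\in U_*\}$ has codimension $o(n^2)$.
	\end{enumerate}
	If the given algorithms are bilinear, then so are the new ones.
\end{lemma}
\begin{proof}
Extend the field to an infinite one, and put $d=\lfloor\nu^{1/3}\rfloor$. Suppose that a subspace $\Gamma\subseteq\cC^*$ of dimension at most $d$ contains $c_i$ for more than $\nu^2/d$ indices $i$. There is a set $D$ of $d$ columns such that $\Gamma$ restricts injectively to the matrices supported on $D$. So every $C$ can be changed in these columns, linearly in $C$, to make all forms in $\Gamma$ vanish. If the rows of $A$ indexed by $D$ are zero, this change does not affect $\tr(ABC)$. We obtain an algorithm whose size is smaller by $d$ and whose length is smaller by more than $\nu^2/d$. After at most $4d$ such steps no such $\Gamma$ remains, and the size is $n\geqslant\nu-4d^2$.

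Let $U_*$ be spanned by $d$ generic matrices of rank one. Since rank-one matrices span $\cC$, any $d$ linearly independent forms among the $c_i$ remain independent on $U_*$, and $\dim U_*=d$. The forms $c_i$ that vanish at a given non-zero $f\in U_*$ therefore span a space of dimension less than $d$, and there are at most $\nu^2/d$ of them. Finally, $\cA^0$ has codimension at most $dn$.
\end{proof}

The next few lemmas concern a single algorithm over an infinite field and a subspace $U\subseteq\cC$ of dimension $K\geqslant1$. We write $\Lambda U$ for the exterior algebra, $\iota_\xi$ for contraction by a linear form $\xi$, and $\int\omega$ for the coefficient of $\omega$ in top degree with respect to some volume element. Put $U_i=U\cap\ker c_i$. The kernel of $\iota_{c_i}$ on $\Lambda U$ is $\Lambda U_i$, and if $U_i\neq U$ this is also its image.

For a graded subspace $N\subseteq\Lambda U\otimes E$ and $0\leqslant x\leqslant1$, define the \emph{weight}
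\[
	|N|_x=\sum_{p=0}^K x^p(1-x)^{K-p}\dim N_p.
\]
Thus $|\Lambda U\otimes E|_x=\dim E$.

\begin{definition}
A \emph{coded space} is a finite-dimensional vector space $V$ with linear maps $\phi_i\colon V\to M_i$, $1\leqslant i\leqslant r$, where $\dim M_i\leqslant2$. Its space of \emph{cycles} $Z(U,V)$ is the kernel of
\[
	\partial=(\iota_{c_i}\otimes\phi_i)_i\colon\ \Lambda U\otimes V\longrightarrow\bigoplus_{i:\,U_i\neq U}\Lambda U_i\otimes M_i.
\]
For $0<x\leqslant1$, put
\[
	z_{U,V}(x)=|Z(U,V)|_x,\qquad
	\alpha_{U,V}(x)=\frac{\dim V-z_{U,V}(x)}{x}=\sum_{p=1}^K x^{p-1}(1-x)^{K-p}\rk\partial_p,
\]
where $\partial_p$ is the restriction of $\partial$ to $\Lambda^pU\otimes V$.
\end{definition}

The spaces $\cW$ and $\cC$ are coded by the $\varphi_i$ and the $c_i$, and a subspace of a coded space is coded by restriction. Contractions anticommute with $\partial$, so $Z(U,V)$ is closed under them.

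\begin{lemma}
	\label{lemma:monotone}
	Let $V'\subseteq V$ be coded spaces.
	\begin{enumerate}[label=(\alph*)]
		\item The function $z_{U,V}-z_{U,V'}$ is non-increasing, with values in $[0,\dim V-\dim V']$.
		\item The function $\alpha_{U,V}$ is non-increasing and at most $\sum_i\dim M_i$. Its value at $1$ is the rank of $(\phi_i)_{i:\,U_i\neq U}$.
	\end{enumerate}
\end{lemma}
\begin{proof}
We first show that $|N|_x$ is non-increasing whenever the graded subspace $N\subseteq\Lambda U\otimes E$ is closed under contractions. Choose bases $f_1,\ldots,f_K$ of $U$ and $(e_l)$ of $E$. Order the subsets $S\subseteq\{1,\ldots,K\}$ by the value of $\sum_{j\in S}2^j$, and order the monomials $f_S\otimes e_l$ first by $S$ and then by $l$. The number of leading monomials of $N_p$ is $\dim N_p$. If $f_S\otimes e_l$ is a leading monomial and $j\in S$, then contraction by $f_j^*$ shows that $f_{S\setminus\{j\}}\otimes e_l$ is one too. Hence $|N|_x$ is a sum over $l$ of the probability that a random set, containing each element independently with probability $x$, lies in a family closed under taking subsets. Each such probability is non-increasing in $x$.

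For (a), apply this to $Z(U,V)/Z(U,V')\subseteq\Lambda U\otimes(V/V')$.

For (b), choose a non-zero $f\in U$ outside all the proper subspaces $U_i$. Projection identifies each of them with $U/kf$. The image of $\partial$ becomes a graded subspace of $\Lambda(U/kf)\otimes\bigoplus M_i$, closed under contraction by the forms that vanish at $f$. Its weight is $\alpha_{U,V}(x)$. Lastly, $\alpha_{U,V}(1)=\rk\partial_K$, and $\iota_{c_i}$ is injective on $\Lambda^KU$ when $U_i\neq U$.
\end{proof}

To compare $U$ with a subspace $U'$ of dimension $s$, choose the basis so that $f_1,\ldots,f_s$ span $U'$, and let $R=\{s+1,\ldots,K\}$. Write each $\psi\in\Lambda U\otimes V$ as
\[
	\psi=\sum_{S\subseteq R}\psi_S\wedge f_S,\qquad\psi_S\in\Lambda U'\otimes V.
\]
With the order on subsets used above, define the spaces of leading coefficients of a graded subspace $N$ by
\[
	N^S=\{\psi_S\mid\psi\in N,\ \psi_{S'}=0\text{ for all }S'>S\}\subseteq\Lambda U'\otimes V.
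\]

\begin{lemma}
	\label{lemma:leading}
	If $S\subseteq R$ contains each element independently with probability $x$, then $|N|_x=\mathbb{E}\,|N^S|_x$. Moreover $Z(U,V)^S\subseteq Z(U',V)$. In particular, $z_{U,V}\leqslant z_{U',V}$.
\end{lemma}
\begin{proof}
The $N^S$ are the successive quotients of a filtration of $N$, so $\dim N_p=\sum_S\dim N^S_{p-|S|}$. This gives the first claim. The coefficient of $f_S$ in $(\iota_{c_i}\otimes\phi_i)\psi$ is $(\iota_{c_i}\otimes\phi_i)\psi_S$ plus terms involving the $\psi_{S\cup\{j\}}$, $j\in R\setminus S$. These terms vanish when $\psi_{S'}=0$ for all $S'>S$, which gives the second claim.
\end{proof}

The following lemma limits the growth of two orthogonal spaces.

\begin{lemma}
	\label{lemma:orthogonal}
	Let $V,V'$ be coded by $\phi_i\colon V\to M_i$ and $\phi'_i\colon V'\to M_i$, where each $M_i$ has a perfect pairing. Suppose that $\sum_ic_i(f)\langle\phi_iv,\phi'_iv'\rangle=0$ for all $f\in U$, $v\in V$, $v'\in V'$. Then
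	\[
		\alpha_{U,V}(x)+\alpha_{U,V'}(1-x)\leqslant\sum_i\dim M_i\qquad(0<x<1).
	\]
\end{lemma}
\begin{proof}
Suppose $U_i\neq U$, and let $\omega\in\Lambda^pU$, $\omega'\in\Lambda^{K+1-p}U$. Since $\iota_{c_i}(\omega\wedge\iota_{c_i}\omega')=\iota_{c_i}\omega\wedge\iota_{c_i}\omega'$, the rule
\[
	(\iota_{c_i}\omega,\ \iota_{c_i}\omega')\longmapsto\int\omega\wedge\iota_{c_i}\omega'
\]
is the wedge pairing of $\Lambda^{p-1}U_i$ with $\Lambda^{K-p}U_i$, up to a non-zero scalar. So it is well defined and perfect. Its value is $c_i(f)$ for a vector $f\in U$ that depends only on $\omega$ and $\omega'$. Tensor these pairings with those of the $M_i$ and sum over $i$. By the hypothesis, the images of $\partial_p$ for $V$ and of $\partial_{K+1-p}$ for $V'$ are orthogonal. Their dimensions therefore add up to at most $\binom{K-1}{p-1}\sum_i\dim M_i$. Multiply by $x^{p-1}(1-x)^{K-p}$ and sum over $p$.
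\end{proof}

We now turn to the splitting into blocks. It rests on a fact about multilinear forms.

\begin{lemma}
	\label{lemma:null}
	Let $\Omega$ be a space of $s$-linear forms on $U$, with $\dim U\geqslant(2m)^s+s$. Suppose that for every array $y=(y_{a,j})\in U^{s\times m}$ the map
	\[
		\ev_y\colon\Omega\to k^{m^s},\qquad\omega\mapsto\big(\omega(y_{1,j_1},\ldots,y_{s,j_s})\big)_{j_1,\ldots,j_s}
	\]
	is not surjective. Then there are linearly independent $f_1,\ldots,f_s\in U$ with $\omega(f_1,\ldots,f_s)=0$ for all $\omega\in\Omega$.
\end{lemma}
\begin{proof}
As $k$ is infinite, $\ev_y$ is not surjective over the field of rational functions in $y$ either. So there are rational functions $\rho_J(y)$, indexed by $J=(j_1,\ldots,j_s)$ and not all zero, such that
\[
	\sum_J\rho_J(y)\,\omega(y_{1,j_1},\ldots,y_{s,j_s})=0\qquad\text{for all }\omega\in\Omega.
\]
After renumbering and rescaling, $\rho_{(1,\ldots,1)}=1$. Fix a point $y$ at which all $\rho_J$ are regular, and replace each $y_{a,1}$ by $y_{a,1}+\varepsilon_af_a$, where $\varepsilon_a^2=0$. For $D\subseteq\{1,\ldots,s\}$, the coefficient $\rho_{J,D}$ of $\prod_{a\in D}\varepsilon_a$ in $\rho_J$ is a multilinear form in $(f_a)_{a\in D}$ that does not depend on $\omega$.

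Take the coefficient of $\varepsilon_1\cdots\varepsilon_s$ in the relation. It expresses $\omega(f_1,\ldots,f_s)$ as a sum of terms, each having a factor $\rho_{J,D}$ with $D\neq\varnothing$. It is thus enough to make these forms vanish, and there are at most $(2m)^s$ of them. Choose $f_1,\ldots,f_s$ in turn. The forms with $\max D=a$ impose linear conditions on $f_a$, and these have a solution outside the span of $f_1,\ldots,f_{a-1}$.
\end{proof}

\begin{definition}
	\label{def:pair}
A \emph{product pair} consists of coded spaces $(V_1,\phi_{1,i})$ and $(V_2,\phi_{2,i})$ and linear maps $P,Q'\colon V_1\to\Mat_n$ and $Q,P'\colon V_2\to\Mat_n$ such that
\[
	P(v_1)Q(v_2)+P'(v_2)Q'(v_1)=\sum_{i=1}^r\beta_i(\phi_{1,i}v_1,\phi_{2,i}v_2)
\]
for some bilinear maps $\beta_i$ with values in $\Mat_n$. For a subspace $L\subseteq k^n$, put
\begin{align*}
	V_1[L]&=\{v\in V_1\mid\text{the rows of $P(v)$ lie in $L$}\},\\
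	V_2[L^\perp]&=\{v\in V_2\mid\text{the columns of $Q(v)$ lie in $L^\perp$}\}.
\end{align*}
\end{definition}

\Cref{eq:polar} provides three product pairs, which we name after the product $PQ$. The pair $AB$ has $V_1=V_2=\cW$, with $P,P'$ the projection to $\cA$ and $Q,Q'$ the projection to $\cB$. The pair $BC$ has $V_1=\cW$, $V_2=\cC$, and comes from taking $w'=(A',0)$. The pair $CA$ has $V_1=\cC$, $V_2=\cW$, and comes from taking $w'=(0,B')$. In the last two, $P'=Q'=0$.

\begin{lemma}
	\label{lemma:split}
	Let $s\geqslant1$. Suppose that $r\leqslant4n^2$, that $\dim U\geqslant(64s^3)^s+s$, and that $U_i=U$ for at most $n^2/(9s^2)$ indices $i$. Then for every product pair and every $0<x<1$ there are a subspace $U'\subseteq U$ of dimension $s$ and a subspace $L\subseteq k^n$ such that
	\[
		z_{U',V_1[L]}(x)+z_{U',V_2[L^\perp]}(1-x)\geqslant z_{U,V_1}(x)+z_{U,V_2}(1-x)-4n\lceil n/s\rceil.
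	\]
\end{lemma}
\begin{proof}
Put $e=\lceil n/s\rceil$ and $m=32s^3$. Extend all the maps of \cref{def:pair} to coefficients in $\Lambda U$. In every product, the exterior factor coming from $V_1$ is written first.

\emph{Step 1: freeing $e$ rows and $e$ columns.}
For an $e\times n$ matrix $g$ and an $n\times e$ matrix $h$, consider the maps
\[
	F_1^{g,h}(\psi)=\big(gP(\psi),\,Q'(\psi)h\big)\ \text{ on }Z(U,V_1),\qquad
	F_2^{g,h}(\chi)=\big(gP'(\chi),\,Q(\chi)h\big)\ \text{ on }Z(U,V_2).
\]
They depend linearly on $(g,h)$. Fix $(g,h)$ at which both have their greatest rank. Their kernels are $N_1=Z(U,V_1^0)$ and $N_2=Z(U,V_2^0)$, where $V_j^0\subseteq V_j$ is cut out by $2en$ linear equations.

If $F$ has the greatest rank in a linear space of maps over an infinite field, then every $\hat F$ in that space sends $\ker F$ into the image of $F$; otherwise $F+\varepsilon\hat F$ would have larger rank for generic $\varepsilon$. Apply this to $F_1^{\hat g,0}$ and $F_2^{0,\hat h}$. For any $\psi_0\in N_1$, $\chi_0\in N_2$ and any $\hat g,\hat h$, we get cycles $\psi,\chi$ with
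\[
	gP(\psi)=\hat gP(\psi_0),\quad Q'(\psi)h=0,\quad Q(\chi)h=Q(\chi_0)\hat h.
\]
Multiplying the identity of \cref{def:pair} by $g$ and $h$ gives
\[
	\hat g\,P(\psi_0)Q(\chi_0)\,\hat h=\sum_ig\,\beta_i(\phi_{1,i}\psi,\phi_{2,i}\chi)\,h.
\]
Since $\psi$ and $\chi$ are cycles, $\phi_{1,i}\psi$ and $\phi_{2,i}\chi$ have coefficients in the subalgebra $\Lambda U_i$. So the $i$-th term lies in $\Lambda U_i\otimes\Gamma_i$, where $\Gamma_i\subseteq\Mat_e$ is spanned by the values of $g\beta_ih$ and has dimension at most $4$.

Let $\Omega\subseteq\Lambda U$ be spanned by the entries of all the matrices $P(\psi_0)Q(\chi_0)$ with $\psi_0\in N_1$, $\chi_0\in N_2$. Taking matrix units for $\hat g$ and $\hat h$, we obtain
\begin{equation}
	\label{eq:inclusion}
	\Omega\otimes\Mat_e\subseteq\sum_{i=1}^r\Lambda U_i\otimes\Gamma_i.
\end{equation}

\emph{Step 2: choosing $U'$.}
Let $\omega\in\Lambda U$ act as the $s$-linear form $\int y_1\wedge\cdots\wedge y_s\wedge\omega$, and fix an array $y\in U^{s\times m}$. Regard $\ev_y(\omega)$ as a linear form on $(k^m)^{\otimes s}$. Suppose $U_i\neq U$ and $\omega\in\Lambda U_i$. Since $\Lambda^KU_i=0$, the form $\ev_y(\omega)$ vanishes on $H_1\otimes\cdots\otimes H_s$, where
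\[
	H_a=\Big\{\xi\in k^m\ \Big|\ \sum_j\xi_jy_{a,j}\in U_i\Big\}.
\]
Hence $\dim\ev_y(\Lambda U_i)\leqslant m^s-(m-1)^s\leqslant sm^{s-1}$. For the remaining indices we use the bound $m^s$. Applying $\ev_y$ to \cref{eq:inclusion} gives
\[
	e^2\dim\ev_y(\Omega)\leqslant4\Big(\frac{4n^2s}{m}+\frac{n^2}{9s^2}\Big)m^s=\frac{17}{18}\cdot\frac{n^2}{s^2}\,m^s<e^2m^s.
\]
By \cref{lemma:null}, there are independent vectors $f_1,\ldots,f_s$ with
\begin{equation}
	\label{eq:null}
	\int f_1\wedge\cdots\wedge f_s\wedge P(\psi_0)Q(\chi_0)=0\qquad\text{for all }\psi_0\in N_1,\ \chi_0\in N_2.
\end{equation}
Let $U'$ be their span, and extend them to a basis of $U$.

\emph{Step 3: choosing $L$.}
For $S\subseteq R$, let $L_S$ be spanned by the rows of the matrices $P(v)$, where $v\in V_1$ runs over all coefficients of elements of $N_1^S$. By \cref{lemma:leading}, $N_1^S\subseteq Z(U',V_1[L_S])$. We claim that $N_2^{R\setminus S}\subseteq Z(U',V_2[L_S^\perp])$. For this it suffices to show that $P(v)Q(v')=0$ for every such $v$ and every coefficient $v'$ of an element of $N_2^{R\setminus S}$.

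The space $N_1$ is graded and closed under contraction by $f_1^*,\ldots,f_s^*$, so the same holds for $N_1^S$. Hence $v$ itself belongs to $N_1^S$, in degree zero. This means that there is $\psi\in N_1$, homogeneous of degree $|S|$, with $\psi_S=v$ and $\psi_{S'}=0$ for $S'>S$. Choose $\chi\in N_2$ in the same way for $v'$ and $R\setminus S$. In \cref{eq:null} for $\psi$ and $\chi$, only products of $\psi_{S'}$ with $\chi_{R\setminus S'}$ contribute. Such a product vanishes unless $S'\leqslant S$ and $R\setminus S'\leqslant R\setminus S$. Complementation reverses the order, so $S'=S$, and \cref{eq:null} reads $P(v)Q(v')=0$. The claim follows.

Now let $S$ contain each element of $R$ independently with probability $x$. Then $R\setminus S$ contains each with probability $1-x$. By \cref{lemma:leading},
\[
	\mathbb{E}\big[z_{U',V_1[L_S]}(x)+z_{U',V_2[L_S^\perp]}(1-x)\big]\geqslant|N_1|_x+|N_2|_{1-x}.
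\]
By \cref{lemma:monotone}(a), the right side is at least $z_{U,V_1}(x)+z_{U,V_2}(1-x)-4en$. Take $L=L_S$ for an $S$ that achieves at least the mean.
\end{proof}

We remove the error terms by passing to a limit. Take a sequence of algorithms as in \cref{lemma:preparation}, indexed by $\nu$, and fix a non-principal ultrafilter on the indices. From now on, a space means a sequence of spaces, one for each $\nu$. Limits are taken along the ultrafilter, and inclusions are required to hold on a member of it. All coded spaces have dimension at most $2n^2$. Put
\[
	\lambda=\lim r/n^2\leqslant\lambda_0,\qquad\delta(V)=\lim\dim V/n^2.
\]
Call $U\subseteq U_*$ \emph{admissible} if $\lim\dim U=\infty$. For such $U$, put $\bar z_{U,V}=\lim z_{U,V}/n^2$. By \cref{lemma:monotone}, both $\bar z_{U,V}(x)$ and $(\delta(V)-\bar z_{U,V}(x))/x$ are non-increasing, so $\bar z_{U,V}$ is continuous on $(0,1]$. Call $U$ \emph{stable} for $V$ if $\bar z_{U',V}=\bar z_{U,V}$ for all admissible $U'\subseteq U$. Stability passes to admissible subspaces.

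\begin{lemma}
	\label{lemma:stable}
	Given finitely many coded spaces, every admissible $U$ has an admissible subspace that is stable for all of them.
\end{lemma}
\begin{proof}
Let $\Phi(U)$ be the sum of $\int_0^1\bar z_{U,V}(x)\,dx$ over the given spaces. It is bounded, and by \cref{lemma:leading} it does not decrease when $U$ shrinks. Choose admissible $U=U^{(1)}\supseteq U^{(2)}\supseteq\cdots$, nested at every index $\nu$, such that $\Phi(U^{(j+1)})$ is within $1/j$ of the supremum of $\Phi$ over admissible subspaces of $U^{(j)}$. Define $U^{(\infty)}$ at the index $\nu$ to be $U^{(j)}$, where $j\leqslant\nu$ is largest such that $\dim U^{(j)}\geqslant j$ at that index (take $j=1$ if there is none). Then $U^{(\infty)}$ is admissible and contained in every $U^{(j)}$. So $\Phi$ is constant on its admissible subspaces. Stability follows from \cref{lemma:leading} and continuity.
\end{proof}

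\begin{definition}
Let $U$ be stable for $V$. For $t\geqslant0$ and $x=1/(1+t)$, the \emph{growth function} of $V$ is
\[
	G_V(t)=\lim\alpha_{U,V}(x)/n^2=(1+t)\big(\delta(V)-\bar z_{U,V}(x)\big).
\]
A subspace $V'\subseteq V$ \emph{carries $V$ at $t$} if $\bar z_{U,V'}(x)=\bar z_{U,V}(x)$. If $\delta(V)>0$, the \emph{slope} of $V$ at $t>0$ is
\[
	\sigma_V(t)=\inf_{0\leqslant t_1<t_2\leqslant t}\frac{G_V(t_2)-G_V(t_1)}{\delta(V)\,(t_2-t_1)}.
\]
\end{definition}

The slope is non-increasing, and by \cref{lemma:monotone} it takes values in $[0,1]$. Summing over finer and finer partitions of $[0,t]$ gives
\begin{equation}
	\label{eq:growth}
	G_V(t)\geqslant G_V(0)+\delta(V)\int_0^t\sigma_V.
\end{equation}
If the maps coding $V$ have no common kernel, then $G_V(0)=\delta(V)$, by \cref{lemma:monotone}(b) and \cref{lemma:preparation}(b).

Replacing $U$ by an admissible subspace changes neither $G_V$ nor $\sigma_V$. A subspace that carries $V$ continues to do so, because $\bar z_{U,V'}$ can only increase and is bounded by $\bar z_{U,V}$. We may therefore shrink $U$ finitely many times without losing anything already obtained.

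\begin{lemma}
	\label{lemma:carriers}
	Let $U$ be stable for $V$, $V_1$ and $V_2$, and let $t>0$.
	\begin{enumerate}[label=(\alph*)]
		\item If $V'$ and $V''$ carry $V$ at $t$, then so does $V'\cap V''$.
		\item If $V'$ carries $V$ at $t$, then it does so at every $t'\leqslant t$. If also $\delta(V)>0$, then $\sigma_V(t)\geqslant1-\delta(V')/\delta(V)$.
		\item If $V_1,V_2$ form a product pair, then after shrinking $U$ there is $L\subseteq k^n$ such that $V_1[L]$ carries $V_1$ at $t$ and $V_2[L^\perp]$ carries $V_2$ at $1/t$.
	\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $Z(U,V'\cap V'')=Z(U,V')\cap Z(U,V'')$, and codimension in $Z(U,V)$ is subadditive in each degree.

(b) The first claim follows from \cref{lemma:monotone}(a). For $t'\leqslant t$ it gives
\[
	G_V(t')=(1+t')\big(\delta(V)-\delta(V')\big)+\lim\alpha_{U,V'}\big(1/(1+t')\big)/n^2.
\]
The last term is non-decreasing in $t'$ by \cref{lemma:monotone}(b), which proves the second claim.

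(c) Put $x=1/(1+t)$, so that $1-x=1/(1+1/t)$. For each fixed $s$, the hypotheses of \cref{lemma:split} hold on a member of the ultrafilter. At the index $\nu$, apply that lemma with the largest $s\leqslant\nu$ for which they hold. Then $\lim s=\infty$, so $U'$ is admissible and
\[
	\bar z_{U',V_1[L]}(x)+\bar z_{U',V_2[L^\perp]}(1-x)\geqslant\bar z_{U,V_1}(x)+\bar z_{U,V_2}(1-x).
\]
By stability, each term on the left is at most the corresponding term on the right. So equality holds term by term.
\end{proof}

Using all three product pairs together gives the central inequality.

\begin{lemma}
	\label{lemma:slopes}
	If $U$ is stable for $\cW$ and $\cC$, then for every $t>0$
	\[
		1-\sigma_{\cW}(1/t)\leqslant\sigma_{\cW}(t)\,\sigma_{\cC}(t).
	\]
\end{lemma}
\begin{proof}
Apply \cref{lemma:carriers}(c) four times: to the pair $AB$ at $t$ and at $1/t$, to $BC$ at $1/t$, and to $CA$ at $t$. We get subspaces $L_1,\ldots,L_4$ such that each of the following conditions defines a subspace that carries $\cW$ or $\cC$.
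\begin{center}
	\begin{tabular}{c|ll}
		pair & at $t$ & at $1/t$\\\hline
		$AB$ & rows of $A$ in $L_1$ & columns of $B$ in $L_1^\perp$\\
		$AB$ & columns of $B$ in $L_2^\perp$ & rows of $A$ in $L_2$\\
		$BC$ & columns of $C$ in $L_3^\perp$ & rows of $B$ in $L_3$\\
		$CA$ & rows of $C$ in $L_4$ & columns of $A$ in $L_4^\perp$
	\end{tabular}
\end{center}
Let $\ell_j=\lim\dim L_j/n$. By \cref{lemma:carriers}(a) and (b), the conditions at $t$ give
\[
	\sigma_{\cW}(t)\geqslant\frac{(1-\ell_1)+\ell_2}{2},\qquad\sigma_{\cC}(t)\geqslant\max(\ell_3,\,1-\ell_4),
\]
and the conditions at $1/t$ give
\[
	1-\sigma_{\cW}(1/t)\leqslant\frac{(1-\ell_1)\ell_3+\ell_2(1-\ell_4)}{2}.
\]
The last expression is at most the product of the two lower bounds.
\end{proof}

What remains is calculus. We state it for two slope functions, as this is needed in \cref{sec:bilinear}.

\begin{lemma}
	\label{lemma:calculus}
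	Let $\sigma_1,\sigma_2,\tau_1,\tau_2\colon(0,\infty)\to[0,1]$ be non-increasing, with $\int_0^\infty(\tau_1+\tau_2)\leqslant b$. Suppose that
	\begin{align*}
		&\int_0^t\sigma_1+\int_0^{1/t}\sigma_2\leqslant\lambda-2&&\text{for }t>0,\\
		&1-\sigma_2(1/t)\leqslant\sigma_1(t)\tau_1(t),\qquad1-\sigma_1(1/t)\leqslant\sigma_2(t)\tau_2(t)&&\text{for }t\geqslant1.
	\end{align*}
	Then $\lambda\geqslant3.71-b/49$ and $\lambda\geqslant3.8018-b/25$.
\end{lemma}
\begin{proof}
Put
\[
	F(t,y)=\frac1{t^2}-\frac1{t^2+y},\qquad I_j=\int_1^\infty F\big(t,\tau_j(t)\big)\,dt.
\]
We first show that
\begin{equation}
	\label{eq:four}
	\lambda\geqslant4-I_1-I_2.
\end{equation}
Let $D(t)=\lambda-2-\int_0^t\sigma_1-\int_0^{1/t}\sigma_2\geqslant0$ and $\eta(t)=1-\sigma_2(1/t)$. Almost everywhere, $\sigma_1=(1-\eta)/t^2-D'$. Substituting this into $\eta\leqslant\sigma_1\tau_1$ and solving for $\eta$ gives, for almost all $t\geqslant1$,
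\[
	\frac{\eta}{t^2}\leqslant F(t,\tau_1)-wD',\qquad\text{where }w=\frac{\tau_1}{t^2+\tau_1}.
\]
The function $w$ is non-negative and non-increasing, and $w(1)\leqslant\frac12$. By the second mean value theorem, for every $X>1$ there is $\xi\in[1,X]$ with
\[
	-\int_1^XwD'=w(1)\big(D(1)-D(\xi)\big)\leqslant\tfrac12D(1).
\]
Since $\int_1^\infty\eta/t^2\,dt=1-\int_0^1\sigma_2$, we get $1-\int_0^1\sigma_2\leqslant I_1+\frac12D(1)$. By symmetry, $1-\int_0^1\sigma_1\leqslant I_2+\frac12D(1)$. Adding these and inserting the value of $D(1)$ yields \cref{eq:four}.

Next we bound $I=I_j$ in terms of $\tau=\tau_j$. Let $c\in\{5,7\}$, $\kappa=c^{-2}$ and $T=\sqrt{c-1}\geqslant2$. For $1\leqslant t\leqslant T$ and $0\leqslant y\leqslant1$ we have $\partial F/\partial y\geqslant(t^2+1)^{-2}\geqslant\kappa$. As $\tau(t)\leqslant\tau(1)$, it follows that
\[
	F(t,\tau(t))-\kappa\tau(t)\leqslant F(t,1)-\kappa-\big(1-\tau(1)\big)\big((t^2+1)^{-2}-\kappa\big).
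\]
The integral of the last factor over $[1,T]$ is at least its integral over $[1,2]$, which by convexity is at least $\frac{16}{169}-\kappa\geqslant\kappa$. For $T\leqslant t\leqslant\sqrt c$, the inequality of arithmetic and geometric means gives
\[
	F(t,y)-\kappa y=\frac1{t^2}+\kappa t^2-\Big(\frac1{t^2+y}+\kappa(t^2+y)\Big)\leqslant\Big(\frac1t-\frac tc\Big)^2.
\]
On this interval $1/t-t/c$ is non-negative and convex, so it is bounded by its chord. For $t\geqslant\sqrt c$ we have $F(t,y)\leqslant y/t^4\leqslant\kappa y$. Adding the three ranges and using $\tau(1)\leqslant\int_0^1\tau$, we obtain $I\leqslant\gamma_c+\kappa\int_0^\infty\tau$, where
\[
	\gamma_c=1-\frac1T-\arctan T+\frac\pi4-\frac T{c^2}+\frac{\sqrt c-T}{3}\Big(\frac1T-\frac Tc\Big)^2.
\]
Here $\gamma_7=0.1441\ldots<0.145$ and $\gamma_5=0.09903\ldots<0.0991$. By \cref{eq:four}, $\lambda\geqslant4-2\gamma_c-b/c^2$ for both values of $c$.
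\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
If the theorem fails, then \cref{lemma:preparation} applies with $\lambda_0=3.6$. Choose $U$ stable for $\cW$ and $\cC$.

By \cref{eq:polar}, the space $V=V'=\cA^0\oplus\cB$ satisfies the hypothesis of \cref{lemma:orthogonal}. It has codimension $o(n^2)$ in $\cW$, so \cref{lemma:monotone}(a) lets us replace it by $\cW$ in the limit:
\[
	G_{\cW}(t)+G_{\cW}(1/t)\leqslant2\lambda.
\]
Also $G_{\cC}\leqslant\lambda$ by \cref{lemma:monotone}(b). Since $G_{\cW}(0)=\delta(\cW)=2$ and $G_{\cC}(0)=\delta(\cC)=1$, \cref{eq:growth} turns these into
\begin{equation}
	\label{eq:budgets}
	\int_0^t\sigma_{\cW}+\int_0^{1/t}\sigma_{\cW}\leqslant\lambda-2,\qquad\int_0^\infty\sigma_{\cC}\leqslant\lambda-1.
\end{equation}
Together with \cref{lemma:slopes}, these are the hypotheses of \cref{lemma:calculus} for $\sigma_1=\sigma_2=\sigma_{\cW}$, $\tau_1=\tau_2=\sigma_{\cC}$ and $b=2\lambda-2$. Hence $\lambda\geqslant3.71-(2\lambda-2)/49$, that is, $51\lambda\geqslant183.79$. So $\lambda>3.603$, contrary to $\lambda\leqslant3.6$.
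\end{proof}

\section{Bilinear algorithms}
\label{sec:bilinear}

In a bilinear algorithm, a product can be removed by one linear condition on $A$ alone or on $B$ alone. This improves the second inequality in \cref{eq:budgets}.

\begin{theorem}
	\label{thm:rank}
	There is an $n_1$ such that $\bR_k(n)>3.63\,n^2$ for every field $k$ and every $n\geqslant n_1$.
\end{theorem}
\begin{proof}
Suppose not, and apply \cref{lemma:preparation} with $\lambda_0=3.63$. Now
\[
	\tr(ABC)=\sum_iu_i(A)\,v_i(B)\,c_i(C),
\]
so $\cA$ and $\cB$ are coded by the $u_i$ and the $v_i$, and form a product pair with $P(A)=A$, $Q(B)=B$, $P'=Q'=0$. Choose $U$ stable for both. \Cref{lemma:orthogonal} for $\cA^0$ and $\cB$, followed by \cref{eq:growth}, gives
\[
	\int_0^t\sigma_{\cA}+\int_0^{1/t}\sigma_{\cB}\leqslant\lambda-2\qquad(t>0).
\]

By \cref{lemma:carriers}(c), after shrinking $U$ there is $L$ such that $\cA'=\cA[L]$ and $\cB'=\cB[L^\perp]$ carry $\cA$ and $\cB$ at $1$. Changing $\dim L$ by one does not affect this, so we may assume $0\neq L\neq k^n$. Put $\ell=\lim\dim L/n$, and note that $\cA'\cB'=0$.

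Choose a set $S$ of $\dim\cA'$ indices such that the $u_i$, $i\in S$, restrict to a basis of the dual of $\cA'$. Every $A$ is congruent modulo $\cA'$ to a unique $\hat A$ on which these forms vanish. For $B\in\cB'$,
\[
	\tr(ABC)=\tr(\hat ABC)=\sum_{i\notin S}u_i(\hat A)\,v_i(B)\,c_i(C).
\]
Let $\cC_1$ be the space $\cC$ coded by $c_i$ for $i\notin S$, with $M_i=0$ for $i\in S$. The identity shows that $\cB'$ and $\cC_1$ form a product pair, with product $BC$. As $L^\perp\neq0$, it also shows that the maps coding $\cC_1$ have no common kernel. In the same way, removing $\dim\cB'$ indices gives a coded space $\cC_2$ such that $\cC_2$ and $\cA'$ form a product pair, with product $CA$. Shrink $U$ to be stable for $\cA',\cB',\cC_1,\cC_2$ as well. By \cref{lemma:monotone}(b) and \cref{eq:growth},
\[
	\int_0^\infty\sigma_{\cC_1}\leqslant\lambda-\ell-1,\qquad\int_0^\infty\sigma_{\cC_2}\leqslant\lambda-(1-\ell)-1.
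\]

Let $t\geqslant1$. Apply \cref{lemma:carriers}(c) to $(\cA,\cB)$ at $t$ and to $(\cB',\cC_1)$ at $1/t$. This gives $L_1$ and $L_2$, of limiting relative dimensions $\ell_1$ and $\ell_2$, with $\sigma_{\cA}(t)\geqslant1-\ell_1$ and $\sigma_{\cC_1}(t)\geqslant\ell_2$. Since $1/t\leqslant1$, the space $\cB'$ carries $\cB$ at $1/t$. So the matrices in $\cB'$ with columns in $L_1^\perp$ and rows in $L_2$ also carry $\cB$ at $1/t$, and
\[
	1-\sigma_{\cB}(1/t)\leqslant(1-\ell_1)\ell_2\leqslant\sigma_{\cA}(t)\,\sigma_{\cC_1}(t).
\]
Likewise, the pairs $(\cA,\cB)$ at $1/t$ and $(\cC_2,\cA')$ at $t$ give $1-\sigma_{\cA}(1/t)\leqslant\sigma_{\cB}(t)\,\sigma_{\cC_2}(t)$.

Thus \cref{lemma:calculus} applies with $b=2\lambda-3$. It yields $\lambda\geqslant3.8018-(2\lambda-3)/25$, that is, $27\lambda\geqslant98.045$. So $\lambda>3.631$, a contradiction.
\end{proof}

\section{Limits of the argument}

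\begin{itemize}
\item Little is lost in \cref{lemma:calculus}. Put $T=2.6$, let $\sigma_{\cC}$ be the indicator function of $(0,T]$, and let
\[
	\sigma_{\cW}(t)=\begin{cases}
		1,&t<1/T,\\
		1/(1+t^2),&1/T\leqslant t\leqslant T,\\
		0,&t>T.
	\end{cases}
\]
These functions satisfy \cref{lemma:slopes} and \cref{eq:budgets} with $\lambda=3.61$, because the left side of the first inequality in \cref{eq:budgets} has maximum $2/T+2\arctan T-\pi/2<1.61$. A substantially better constant in \cref{thm:main} therefore needs a further inequality.
\item The proofs pass to a limit, and we have not computed $n_0$ or $n_1$. They say nothing about small matrices.
\item \Cref{lemma:orthogonal} uses exact orthogonality, so the argument does not apply to border rank. For bounds on border rank see \cite{LandsbergOttaviani,LandsbergMichalek}.
\item The results do not decide whether $\bL_k(n)/n^2$ is unbounded.
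\end{itemize}

\section*{AI use declaration}
The arguments and the text of this paper were produced by an AI system. They have not been checked by a proof assistant.

\begin{thebibliography}{99}

\bibitem{AlderStrassen}
A.~Alder and V.~Strassen, \emph{On the algorithmic complexity of associative algebras}, Theoret. Comput. Sci. \textbf{15} (1981).

\bibitem{AFT}
B.~Alexeev, M.~Forbes and J.~Tsimerman, \emph{Tensor rank: some lower and upper bounds}, IEEE Conference on Computational Complexity, 2011; arXiv:1102.0072.

\bibitem{AHH}
A.~Aramova, J.~Herzog and T.~Hibi, \emph{Gotzmann theorems for exterior algebras and combinatorics}, J. Algebra \textbf{191} (1997).

\bibitem{BDE}
A.~Bik, J.~Draisma and R.~H.~Eggermont, \emph{Polynomials and tensors of bounded strength}, Commun. Contemp. Math. \textbf{21} (2019).

\bibitem{Blaser99}
M.~Bl\"aser, \emph{A $\frac52n^2$-lower bound for the rank of $n\times n$-matrix multiplication over arbitrary fields}, FOCS 1999, 45--50.

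\bibitem{Blaser01}
M.~Bl\"aser, \emph{A $\frac52n^2$-lower bound for the multiplicative complexity of $n\times n$-matrix multiplication}, STACS 2001.

\bibitem{Bshouty}
N.~H.~Bshouty, \emph{A lower bound for matrix multiplication}, SIAM J. Comput. \textbf{18} (1989), 759--765.

\bibitem{BCS}
P.~B\"urgisser, M.~Clausen and M.~A.~Shokrollahi, \emph{Algebraic complexity theory}, Springer, 1997.

\bibitem{Draisma}
J.~Draisma, \emph{Topological Noetherianity of polynomial functors}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem{Flanders}
H.~Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962).

\bibitem{Green}
M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984).

\bibitem{Landsberg}
J.~M.~Landsberg, \emph{New lower bounds for the rank of matrix multiplication}, SIAM J. Comput. \textbf{43} (2014); arXiv:1206.1530.

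\bibitem{LandsbergMichalek}
J.~M.~Landsberg and M.~Micha{\l}ek, \emph{A $2n^2-\log_2(n)-1$ lower bound for the border rank of matrix multiplication}, arXiv:1608.07486.

\bibitem{LandsbergOttaviani}
J.~M.~Landsberg and G.~Ottaviani, \emph{New lower bounds for the border rank of matrix multiplication}, Theory Comput. \textbf{11} (2015); arXiv:1112.6007.

\bibitem{Lovitz}
B.~Lovitz, \emph{Explicit tensors beyond the linear flattening barrier}, arXiv:2610.08504.

\bibitem{MassarentiRaviolo}
A.~Massarenti and E.~Raviolo, \emph{On the rank of $n\times n$ matrix multiplication}, arXiv:1211.6320.

\bibitem{Pan}
V.~Ya.~Pan, \emph{Methods of computing values of polynomials}, Russian Math. Surveys \textbf{21} (1966).

\bibitem{Shpilka}
A.~Shpilka, \emph{Lower bounds for matrix product}, SIAM J. Comput. \textbf{32} (2003); arXiv:cs/0201001.

\bibitem{Strassen}
V.~Strassen, \emph{Vermeidung von Divisionen}, J. Reine Angew. Math. \textbf{264} (1973).

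\end{thebibliography}

\end{document}
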